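\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\spn}{span}

\title{Memory and precision lower bounds for convex quadratic minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tradeoffs between memory and query complexity are known for nonsmooth convex optimization, but have been missing for convex quadratics with exact gradients. There the conjugate gradient method seems to leave no room for one: it stores a few vectors, and it terminates in $K$ steps when the Hessian has $K$ distinct eigenvalues. We show that a tradeoff appears once memory is counted in bits. For such quadratics, with the dimension $n$ and the condition number $\kappa$ sufficiently large polynomials in $K$, we prove two results for arbitrary randomized algorithms and constant accuracy: (1) with $S\ge n$ bits of memory, $\Omega(nK^2\log\kappa/S)$ queries are needed, and $\Theta(nK\log\kappa)$ bits are necessary and sufficient for $O(K)$ queries; (2) if the query vectors have $B$ bits per coordinate, the query complexity is $\Theta(K+K^2\log\kappa/B)$, even with exact responses and unlimited memory. The main tool is a structure theorem: on a randomly rotated matrix, every algorithm whose queries have a short description applies a polynomial that is stable near the eigenvalues.
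\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the minimization of a convex quadratic on $\R^n$ from gradient queries, or equivalently the solution of a positive definite system $Ax=b$ from matrix-vector products. The standard algorithm is the conjugate gradient method (CG)~\cite{HS52}. Its main advantage over other first-order methods is that it adapts to the spectrum. In particular, if $A$ has only $K$ distinct eigenvalues, then CG finds the solution in $K$ steps, whatever the condition number. It does so while storing a constant number of vectors.

The situation for general convex functions is very different. Woodworth and Srebro~\cite{WS19} asked whether optimal query complexity requires superlinear memory. Marsden, Sharan, Sidford and Valiant~\cite{MSSV22} showed that it does, and their tradeoff has since been strengthened several times~\cite{BZJ23,CP23,MNS26}. The hard instances in all of these works are nonsmooth, and tradeoffs for smooth and for more structured objectives are posed as open problems in~\cite{MSSV22}. Quadratics are the most basic such objectives.

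There is a reason to suspect a tradeoff even for quadratics. The finite termination of CG is a statement about real numbers, and it fails in floating point. Greenbaum~\cite{Gre89} showed that finite precision CG competes with \emph{stable} polynomials, which are accurate on small intervals around the eigenvalues. Musco, Musco and Sidford~\cite{MMS18} showed that stable polynomials may need a much higher degree. They noted that this is not a lower bound for algorithms, and asked whether a finite precision method could do better than apply a stable polynomial.

Two obstacles stand in the way of a general lower bound. First, the known memory lower bounds hide information behind a maximum, so that the oracle reveals a new piece of the function only at carefully chosen points. The gradient of a quadratic is affine, and no such mechanism is available. Second, rounding error analysis does not apply to an arbitrary algorithm with an exact oracle. Such an algorithm can split a vector into digits and query the digits separately, or it can return to an earlier rounding error and correct it.

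Our setting is as follows. Let $\cA(n,K,\kappa)$ be the set of real symmetric $n\times n$ matrices with at most $K$ distinct eigenvalues, all in $[1,\kappa]$. The algorithm is given a unit vector $b$. It may query the value and the gradient of $\Phi(x)=\frac12x^\top Ax-b^\top x$ at any point $q$, which amounts to receiving $Aq$. Write $x_\star=A^{-1}b$ and $\norm x_A^2=x^\top Ax$. We ask only for constant accuracy: the output $\hat x$ should satisfy
\begin{equation}\label{eq:goal}
 \norm{\hat x-x_\star}_A\le\tfrac12\norm{x_\star}_A\,,
 \qquad\text{that is,}\qquad
 \Phi(\hat x)-\Phi(x_\star)\le\tfrac14\,\bigl(\Phi(0)-\Phi(x_\star)\bigr)\,,
\end{equation}
with probability at least $2/3$ for every $A\in\cA(n,K,\kappa)$. Randomness and computation are free. As far as we know, earlier results did not exclude an algorithm for this problem with $O(K)$ queries and $O(n\log(n\kappa))$ bits of memory.

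\subsection{Our contributions}

We rule out such an algorithm, and we determine how much memory and precision finite termination requires. In Theorems~\ref{thm:inf_memory} and~\ref{thm:inf_precision}, $K$ is large, $K^{40}\le\kappa\le e^K$, and $K^3\log\kappa\le n\le\kappa^K$. We have not optimized the exponent $40$.

\paragraph{Lower bounds for bounded memory.}
Our first result is a memory-query tradeoff in the model of~\cite{WS19,MSSV22}.

\begin{theorem}[informal, see Corollary~\ref{cor:tradeoffs} and Theorem~\ref{thm:upper}]\label{thm:inf_memory}
An algorithm with $S\ge n$ bits of memory needs $\Omega(K+nK^2\log\kappa/S)$ queries to achieve~\eqref{eq:goal}. The least memory with which $O(K)$ queries suffice is $\Theta(nK\log\kappa)$ bits.
\end{theorem}

For example, take $K=\lfloor n^{1/3}\rfloor$ and $\kappa=K^{40}$, which the formal statement allows. Then $O(n^{1/3})$ queries suffice with $O(n^{4/3}\log n)$ bits, whereas $n^{4/3-\delta}$ bits force $\Omega(n^{1/3+\delta})$ queries for every $\delta\in[0,1/3]$. Thus linear memory costs a quadratic slowdown. By Greenbaum's theorem, CG with $O(K\log\kappa)$ bits per number achieves~\eqref{eq:goal} in $K$ steps. Theorem~\ref{thm:inf_memory} shows that this implementation is Pareto optimal up to constants.

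\paragraph{Lower bounds for bounded precision.}
The proof uses the memory bound only to limit the number of possible queries. It therefore applies to algorithms with unlimited memory whose query vectors are short. In this model the entire tradeoff is tight.

\begin{theorem}[informal, see Corollary~\ref{cor:tradeoffs} and Theorem~\ref{thm:upper}]\label{thm:inf_precision}
For every integer $B\ge1$, if the query vectors have $B$ bits per coordinate, then the query complexity of~\eqref{eq:goal} is $\Theta(K+K^2\log\kappa/B)$.
\end{theorem}

The algorithm in Theorem~\ref{thm:inf_precision} sees each product $Aq$ exactly and computes with real numbers. Hence neither reorthogonalization, nor blocking, nor iterative refinement can restore finite termination if the vectors passed to $A$ have $O(\log\kappa)$ bits per coordinate: $\Omega(K^2)$ products are then necessary. Varying the precision from step to step does not help either, since our bound depends only on the total length of the queries. Both lower bounds hold when the eigenvalues are known in advance. They also hold for the task of finding an approximate smallest eigenvector.

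\paragraph{Stable polynomials are unavoidable.}
These results follow from a statement that is valid for every spectrum.

\begin{theorem}[informal, see Theorem~\ref{thm:stability}]\label{thm:inf_stability}
Let $A$ be a randomly rotated matrix whose $K$ eigenvalues have equal multiplicity $n/K\gg T$. Suppose that an algorithm makes $T$ queries of total length $M$ bits. Then every vector in the span of its queries is described by a polynomial of degree less than $T$. Near the $i$-th eigenvalue, this polynomial exceeds its size on the spectrum by a factor of at most about $e^{H_i}$, where $\sum_iH_i=O(T+M/n)$.
\end{theorem}

So stable polynomials govern all algorithms, provided that precision is treated as a budget which the algorithm may distribute among the eigenvalues. This qualification is necessary. The degree bound $\kappa^{\Omega(1)}$ of~\cite{MMS18} for matrices with polylogarithmically many eigenvalues is not a query lower bound in our model, as Theorem~\ref{thm:upper} shows. We do not address whether it describes floating point CG itself.

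We leave two questions open. Our lower bounds stop at $n/K$ queries, and we do not know whether they continue up to $n$. Also, Theorem~\ref{thm:inf_memory} is tight at $S=\Theta(nK\log\kappa)$, but we have no matching algorithm for much smaller $S$.

\subsection{Related work}

\paragraph{Memory lower bounds.}
The tradeoff of~\cite{MSSV22} for Lipschitz convex functions was improved by Blanchard, Zhang and Jaillet~\cite{BZJ23}, by Chen and Peng~\cite{CP23}, and by Menart, Nikolov and Shamir~\cite{MNS26}. The last of these works gives $\widetilde\Omega(n^2/\sqrt S)$ queries for randomized algorithms. Stronger tradeoffs hold for feasibility problems~\cite{Bla24,YB26}. These query bounds are superlinear in $n$, unlike ours, but they do not apply to quadratics. We share one principle with them: a subspace with a short description cannot be nearly orthogonal to a large random subspace. Our union bound in Section~\ref{sec:cost} is a determinant version of an argument in~\cite{MNS26}. For least squares, memory lower bounds are known when the equations arrive in a stream~\cite{DKS19,SSV19}. In that model the algorithm cannot query the full gradient. Lower bounds for oracles that \emph{return} few bits~\cite{BKM25} are also of a different nature, since our oracle returns real vectors.

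\paragraph{Krylov methods in finite precision.}
The closest earlier work is~\cite{MMS18}. It proves a degree lower bound for stable polynomials on a geometrically spaced spectrum, by averaging the logarithm of the polynomial against a power weight, one root at a time. Half of our hard spectrum is of this type, and Lemma~\ref{lem:growth} adapts their averaging argument to bounds that vary from one eigenvalue to the next. Stable methods with small memory for clustered spectra are given in~\cite{KMSSVY22}. The precision that CG itself needs in order to converge in $n$ steps is the subject of~\cite[Problem 2.17]{Ams26}. For explicitly given sparse matrices with short entries, bit complexity upper bounds are proved in~\cite{PV21,Kel26}. These are consistent with our results, which concern real matrices accessed through an oracle.

\paragraph{Matrix-vector query lower bounds.}
Without constraints on memory or precision, Krylov methods are essentially optimal for linear systems, both among deterministic algorithms~\cite{Nem92} and among randomized ones~\cite{BHSW20,DEM26,Sha26}. Chewi, de Dios Pont, Li, Lu and Narayanan~\cite{CDLLN24} showed that on rotationally invariant inputs every adaptive algorithm can be simulated by a block Krylov method. This reduction was applied in~\cite{BN23,DEM26}. Proposition~\ref{prop:recurrence} is a version of it, and our proof of that proposition follows Shamir~\cite{Sha26}. The usual conclusion of the reduction is a degree bound, which cannot give more than $K$ queries on $\cA(n,K,\kappa)$.

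\section{Technical overview}

We outline the two parts of the proof. The first is carried out in Section~\ref{sec:stability} and the second in Section~\ref{sec:lower}.

\subsection{Stable polynomials from short queries}

Let $A=UDU^\top$ with $U$ Haar distributed, and let the columns of $X$ be the orthonormalized queries, written in the eigenbasis. By rotational invariance, each query is a combination of earlier queries, earlier responses, and one fresh Gaussian vector. Solving this recurrence expresses the component of $X$ in the $i$-th eigenspace through the value $F(\lambda_i)$ of a matrix polynomial $F$ of degree less than $T$.

When $T\ge K$, the degree says nothing about these $K$ values. We use instead that the recurrence is \emph{triangular} and \emph{linear} in $D$. Consequently, $F(z)$ is obtained from $F(\lambda_i)$ by multiplication with the inverse of a matrix $I-(z-\lambda_i)Y$ of determinant one. That inverse is large only if $Y$ has large singular values. These in turn require $(D-\lambda_i)X$ to have small singular values. In words, \emph{the polynomial can be unstable at $\lambda_i$ only if the span of the queries contains an accurate eigenvector for $\lambda_i$}.

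This criterion depends only on the final span, so it already accounts for digit splitting and for late corrections. It also makes instability easy to price. Specifying an eigenvector of a random matrix to accuracy $e^{-H}$ takes about $nH$ bits. Eigenvectors for different eigenvalues are orthogonal, so their costs add. This gives the budget in Theorem~\ref{thm:inf_stability}.

\subsection{A spectrum on which stable polynomials fail}

We place $K/2$ \emph{low} eigenvalues at Chebyshev nodes in $[1,K^2]$, and $K/2$ \emph{high} eigenvalues in geometric progression in $[\rho,\kappa]$, where $\rho=\kappa/K^{24}$. To isolate the smallest eigenvalues, a polynomial must behave on $[0,K^2]$ like one of degree $\Omega(K)$. It then grows to size $\kappa^{\Omega(K)}$ on the circle $|z|=\rho$. Exact CG tolerates this growth by placing a root at each high eigenvalue.

A stable polynomial cannot do so, even when its degree is as large as $K^3$. We show that the logarithm of its size on $|z|=\rho$ is controlled by the \emph{average} of $H_i$ over the high eigenvalues. The reason is that a root lowers the polynomial only at its own scale, and raises it at all larger scales. Hence this average must be $\Omega(K\log\kappa)$, and the total budget must be $\Omega(K^2\log\kappa)$.

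\section{A general stability theorem for matrix-vector algorithms}\label{sec:stability}

\subsection{Overview}

Logarithms are natural, $\norm\cdot$ is the Euclidean or operator norm, and $s_1(\cdot)\ge s_2(\cdot)\ge\cdots$ are the singular values. All maps that define an algorithm are measurable.

\begin{definition}[query length]\label{def:length}
A $T$-query algorithm chooses each query $q_t\in\R^n$ as a function of $b$, a random seed, and $Aq_1,\dots,Aq_{t-1}$. Its output is a function of $b$, the seed, and all the responses. It has \emph{query length} at most $M\in[0,\infty]$ if, for each $b$ and each seed, the tuple $(q_1,\dots,q_T)$ takes at most $2^M$ values as $A$ varies. The value $M=\infty$ imposes no restriction.
\end{definition}

\begin{definition}[bounded memory]\label{def:memory}
An algorithm has \emph{$S$ bits of memory} if it maintains a state in $\{0,1\}^S$, each query and the output are functions of the current state, and the next state is a function of the current state and the response. These functions may also depend on the time, on $b$, and on the seed.
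\end{definition}

Queries with $B$ bits per coordinate, in any fixed encoding, give $M\le nBT$. An algorithm with $S$ bits of memory has $M\le ST$, because its sequence of states determines its queries.

Let $K$ be even and let $\lambda_1,\dots,\lambda_K$ be distinct real numbers, with gaps $\gamma_i=\min_{j\ne i}|\lambda_i-\lambda_j|$. Let $D$ be an $n\times n$ diagonal matrix in which each $\lambda_i$ appears $\lfloor n/K\rfloor$ or $\lceil n/K\rceil$ times. The \emph{Haar ensemble} with this spectrum is the law of $A=UDU^\top$, where $U$ is a uniformly random orthogonal matrix. We write $\Pi_i$ and $P_i=U\Pi_iU^\top$ for the spectral projections of $D$ and $A$ at $\lambda_i$. This section proves the following theorem.

\begin{theorem}[short queries give stable polynomials]\label{thm:stability}
Let $A$ be drawn from the Haar ensemble. Consider a deterministic algorithm with $T\ge1$ queries and query length at most $M$, where $n\ge100KT$. With probability at least $1-4Ke^{-n/(200K)}$, there are $H_1,\dots,H_K\in[0,\infty]$ with
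\begin{equation}\label{eq:budget}
 \sum_{i=1}^KH_i\le9\,\Bigl(T+\frac Mn\Bigr)
\end{equation}
and with the following property. For every unit vector $x\in\spn\{q_1,\dots,q_T\}$, there is a polynomial $f$ of degree less than $T$, with coefficients in $\R^T$, such that for all $i$:
\begin{enumerate}
 \item[\textup{(a)}] $\frac12\norm{f(\lambda_i)}\le\sqrt K\,\norm{P_ix}\le2\norm{f(\lambda_i)}$.
 \item[\textup{(b)}] $\norm{f(z)}\le6\sqrt K\,e^{H_i}$ for all $z\in\CC$ with $|z-\lambda_i|\le\gamma_i/(20\sqrt K\,T^2)$.
\end{enumerate}
\end{theorem}

We may assume that the queries are orthonormal. To arrange this, apply the Gram--Schmidt procedure online. Whenever a query lies in the span of the vectors already queried, use the first standard basis vector outside that span in its place. The original responses are recovered by linearity, and the new span contains the old one. The new tuple is a function of the old one, so the query length does not increase.

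Let $Q=(q_1,\dots,q_T)$ and $X=U^\top Q=(x_1,\dots,x_T)$. Let $\delta_{i,1}\le\dots\le\delta_{i,T}$ be the singular values of $(D-\lambda_i)X$, and define
\begin{equation}\label{eq:H}
 r_i=\frac{\gamma_i}{4T}\,,\qquad
 H_i=\sum_{j=1}^T\log\max\Bigl\{1,\frac{r_i}{\delta_{i,j}}\Bigr\}\,.
\end{equation}
Thus $H_i$ is the total accuracy of the approximate eigenvectors for $\lambda_i$ in the span of the queries. The theorem rests on two propositions, proved in Sections~\ref{sec:recurrence} and~\ref{sec:cost}.

\begin{proposition}[triangular Krylov recurrence]\label{prop:recurrence}
After enlarging the probability space, there is a matrix $G\in\R^{n\times T}$ with i.i.d.\ $\mathcal N(0,1/n)$ entries such that, almost surely,
\begin{equation}\label{eq:recurrence}
 X=XN_0+DXN_1+G\Delta
\end{equation}
for some strictly upper triangular $N_0,N_1\in\R^{T\times T}$ and some diagonal $\Delta\in\R^{T\times T}$. The matrices $N_0,N_1,\Delta$ are random and may depend on $G$.
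\end{proposition}

\begin{proposition}[the cost of approximate eigenvectors]\label{prop:cost}
With probability at least $1-2e^{-n/9}$, the numbers~\eqref{eq:H} satisfy~\eqref{eq:budget}.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
The singular values of an $m\times T$ standard Gaussian matrix, $m\ge T$, lie within $\sqrt T+t$ of $\sqrt m$ with probability at least $1-2e^{-t^2/2}$~\cite[Theorem II.13]{DS01}. Each $\Pi_i$ has rank between $0.99\,n/K$ and $1.01\,n/K$, and $\sqrt T\le0.1\sqrt{n/K}$. Taking $t=0.1\sqrt{n/K}$, we find that with probability at least $1-2Ke^{-n/(200K)}$,
\begin{equation}\label{eq:isometry}
 \tfrac12\norm v\le\sqrt K\,\norm{\Pi_iGv}\le2\norm v\qquad\text{for all $i$ and all $v\in\R^T$}\,.
\end{equation}
Summing the squares over $i$ gives $\norm G\le2$. We work on the event that~\eqref{eq:budget}, \eqref{eq:recurrence} and~\eqref{eq:isometry} hold, which has the claimed probability. The rest of the argument is deterministic.

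For $z\in\CC$, set
\[
 L(z)=I-N_0-zN_1\,,\qquad F(z)=\Delta L(z)^{-1}\,,\qquad Y(z)=N_1L(z)^{-1}\,.
\]
Since $L(z)^{-1}=\sum_{j<T}(N_0+zN_1)^j$, the matrix $F(z)$ is a polynomial in $z$ of degree less than $T$, and $Y(z)$ is strictly upper triangular. Equation~\eqref{eq:recurrence} says that $XL(z)=G\Delta+(D-z)XN_1$. Therefore
\begin{equation}\label{eq:key}
 X=GF(z)+(D-z)\,X\,Y(z)\,.
\end{equation}
Given a unit vector $x=Qv$, we have $\norm v=1$, and we take $f(z)=F(z)v$.

\smallskip
\underline{\textbf{Proof of (a).}}
Put $z=\lambda_i$ in~\eqref{eq:key} and multiply by $\Pi_i$. This gives $\Pi_iX=\Pi_iGF(\lambda_i)$. As $\norm{P_ix}=\norm{\Pi_iXv}$, claim (a) follows from~\eqref{eq:isometry}. Since $v$ was an arbitrary unit vector, we also obtain $\norm{F(\lambda_i)}\le2\sqrt K$.

\smallskip
\underline{\textbf{Proof of (b).}}
We may assume that $H_i<\infty$, so that $(D-\lambda_i)X$ has full column rank. Let $Y=Y(\lambda_i)$. By~\eqref{eq:key},
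\[
 \norm{(D-\lambda_i)XY}=\norm{X-GF(\lambda_i)}\le1+4\sqrt K\le5\sqrt K\,.
\]
The pseudoinverse of $(D-\lambda_i)X$ has singular values $1/\delta_{i,j}$. Multiplying by it on the left, we get
\begin{equation}\label{eq:Y}
 s_j(Y)\le\frac{5\sqrt K}{\delta_{i,j}}\,,\qquad j=1,\dots,T\,.
\end{equation}
Let $J=I-(z-\lambda_i)Y$. Then $L(z)=JL(\lambda_i)$, and so $F(z)=F(\lambda_i)J^{-1}$. The matrix $J$ is triangular with unit diagonal, so the product of its singular values is $1$. By Weyl's inequality,
\[
 \norm{J^{-1}}=\prod_{j<T}s_j(J)\le\prod_{j\le T}\bigl(1+|z-\lambda_i|\,s_j(Y)\bigr)\,.
\]
In (b) we have $|z-\lambda_i|\le r_i/(5\sqrt K\,T)$. By~\eqref{eq:Y}, the $j$-th factor is then at most
\[
 1+\frac{r_i}{T\delta_{i,j}}\le\Bigl(1+\frac1T\Bigr)\max\Bigl\{1,\frac{r_i}{\delta_{i,j}}\Bigr\}\,.
\]
Hence $\norm{f(z)}\le\norm{F(z)}\le2\sqrt K\,e^{1+H_i}\le6\sqrt K\,e^{H_i}$.
\end{proof}

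\subsection{Reduction to a triangular Krylov recurrence}\label{sec:recurrence}

The coupling below is the form of the block Krylov reduction of~\cite{CDLLN24} given in~\cite{Sha26}. We repeat it because we need the recurrence itself.

\begin{proof}[Proof of Proposition~\ref{prop:recurrence}]
Let $\xi_1,\dots,\xi_T$ be i.i.d.\ $\mathcal N(0,I_n/n)$ and independent of $U$. Let $\cF_t$ be the $\sigma$-algebra generated by $(q_s,Aq_s,x_s,\xi_s)_{s\le t}$, and let $V_t=\spn\{x_s,Dx_s:s\le t\}$. Since $Ux_s=q_s$ and $UDx_s=Aq_s$, the restriction of $U$ to $V_t$ is $\cF_t$-measurable.

We claim that, given $\cF_t$, the matrix $U$ is uniform among the orthogonal matrices with this restriction. By invariance of Haar measure, if $U$ is uniform given its restriction to a subspace, and we reveal the image or the preimage of a known vector, then $U$ is uniform given its restriction to the enlarged subspace. Now $q_t$ is $\cF_{t-1}$-measurable. We pass from $\cF_{t-1}$ to $\cF_t$ by revealing the preimage $x_t$ of $q_t$, then the image of $Dx_t$, and finally the independent vector $\xi_t$. The claim follows by induction.

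Let $R_t$ be the orthogonal projection onto $V_{t-1}^\perp$, which is nonzero because $2T<n$. The vector $R_tx_t$ is the preimage under $U$ of the component of $q_t$ orthogonal to $UV_{t-1}$. Its norm is thus $\cF_{t-1}$-measurable. If it is nonzero, then its direction is uniform in $V_{t-1}^\perp$ given $\cF_{t-1}$, and we set
\[
 g_t=(I-R_t)\,\xi_t+\norm{R_t\xi_t}\,\frac{R_tx_t}{\norm{R_tx_t}}\,.
\]
Otherwise we set $g_t=\xi_t$. In both cases $g_t$ is $\cF_t$-measurable, and its law given $\cF_{t-1}$ is $\mathcal N(0,I_n/n)$. So $G=(g_1,\dots,g_T)$ has the required law. Moreover, $x_t\in V_{t-1}+\R g_t$ almost surely, and this is the $t$-th column of~\eqref{eq:recurrence}.
\end{proof}

\subsection{The cost of approximate eigenvectors}\label{sec:cost}

Fix a set $\mathcal I$ of $K/2$ indices, and let $\Pi=\sum_{i\notin\mathcal I}\Pi_i$. We bound the numbers $H_i$ for $i\in\mathcal I$ by a single determinant, and then show that this determinant is very unlikely to be small.

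\begin{lemma}[eigenvectors force a small determinant]\label{lem:det}
For every $X\in\R^{n\times T}$ with orthonormal columns, $\det(X^\top\Pi X)\le\exp(-2\sum_{i\in\mathcal I}H_i)$.
\end{lemma}

\begin{proof}
Consider the pairs $(i,j)$ with $i\in\mathcal I$ and $\delta_{i,j}<r_i$, and let $p$ be their number. Let $v_{i,j}\in\R^T$ be the corresponding right singular vectors of $(D-\lambda_i)X$. For fixed $i$, these are orthonormal. If $v=v_{i,j}$ and $v'=v_{i',j'}$ with $i\ne i'$, then
\[
 (\lambda_i-\lambda_{i'})\,\langle v,v'\rangle
 =\langle Xv,(D-\lambda_{i'})Xv'\rangle-\langle(D-\lambda_i)Xv,Xv'\rangle\,.
\]
It follows that $|\langle v,v'\rangle|\le(r_i+r_{i'})/|\lambda_i-\lambda_{i'}|\le1/(2T)$. By Gershgorin's theorem, the Gram matrix of any $T+1$ or fewer of these vectors has all eigenvalues at least $1/2$. In particular $p\le T$. Append an orthonormal basis of the orthogonal complement of their span, to obtain the columns of a $T\times T$ matrix $V$ with $|\det V|\ge2^{-p/2}$.

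For $i\in\mathcal I$, we have $\norm{\Pi Xv_{i,j}}\le\delta_{i,j}/\gamma_i\le\delta_{i,j}/(4r_i)$. The other columns of $\Pi XV$ have norm at most $1$. Hadamard's inequality gives
\[
 2^{-p/2}\det(X^\top\Pi X)^{1/2}
 \le\det\bigl((\Pi XV)^\top(\Pi XV)\bigr)^{1/2}
 \le4^{-p}\exp\Bigl(-\sum_{i\in\mathcal I}H_i\Bigr)\,.\qedhere
\]
\end{proof}

\begin{lemma}[negative moments]\label{lem:moments}
Let $X_0$ be a uniformly random $n\times T$ matrix with orthonormal columns, and let $s=\lfloor n/8\rfloor$. Then $\E\det(X_0^\top\Pi X_0)^{-s}\le8^{sT}$.
\end{lemma}

\begin{proof}
Write $X_0=Z(Z^\top Z)^{-1/2}$, where $Z$ is an $n\times T$ standard Gaussian matrix. Then $X_0$ is independent of $Z^\top Z$, and $\det(Z^\top\Pi Z)=\det(X_0^\top\Pi X_0)\det(Z^\top Z)$. By Gram--Schmidt, the Gram determinant of $T$ independent standard Gaussian vectors in $\R^m$ is a product of independent variables $\chi^2_{m-t}$, $0\le t<T$. With $m=\operatorname{rank}\Pi\ge0.49\,n$, we deduce that
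\[
 \E\det(X_0^\top\Pi X_0)^{-s}=\prod_{t=0}^{T-1}\frac{\E(\chi^2_{m-t})^{-s}}{\E(\chi^2_{n-t})^{-s}}\,.
\]
Each denominator is at least $n^{-s}$ by Jensen's inequality. Each numerator equals $\prod_{l=1}^s(m-t-2l)^{-1}$. This is at most $(n/8)^{-s}$, because $m-T-2s\ge n/8$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
Assume that $M<\infty$, and let $y=M/s+4T$. For each \emph{fixed} matrix $Q_0$ with orthonormal columns, $X_0=U^\top Q_0$ is uniform. By Lemma~\ref{lem:moments} and Markov's inequality,
\[
 \Pr\{\det(X_0^\top\Pi X_0)\le e^{-y}\}\le8^{sT}e^{-sy}\le2^{-M}e^{-sT}\,.
\]
The matrix $Q$ lies in a fixed set of at most $2^M$ matrices. By a union bound and Lemma~\ref{lem:det}, we have $\sum_{i\in\mathcal I}H_i\le y/2$ with probability at least $1-e^{-s}$. The same holds for the complement of $\mathcal I$. Since $n\ge200$, we have $s\ge n/9$, and the proposition follows.
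\end{proof}

\section{A lower bound for quadratic minimization via stable polynomials}\label{sec:lower}

We now prove our main lower bound, which is stated in terms of query length.

\begin{theorem}[lower bound on the query length]\label{thm:main}
There are universal constants $c>0$ and $K_0$ with the following property. Let $K\ge K_0$, $\kappa\ge K^{40}$ and $n\ge K^2$. Suppose that a randomized algorithm with $T\le c\min\{n/K,K^3\}$ queries and query length at most $M$ achieves~\eqref{eq:goal} with probability at least $2/3$ for every $A\in\cA(n,K,\kappa)$. Then
\begin{equation}\label{eq:main}
 T\ge cK\qquad\text{and}\qquad T+\frac Mn\ge cK^2\log\kappa\,.
\end{equation}
The same holds if, in place of~\eqref{eq:goal}, the algorithm must output a unit vector $\hat x$ with $\hat x^\top A\hat x\le2\lambda_{\min}(A)$.
\end{theorem}

\begin{corollary}[tradeoffs for memory and precision]\label{cor:tradeoffs}
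Let $K\ge K_0$, $K^{40}\le\kappa\le e^K$, $n\ge K^2$ and $B\ge1$. Suppose that an algorithm for either task in Theorem~\ref{thm:main} has at most $nB$ bits of memory, or that its queries have at most $B$ bits per coordinate. Then it makes
\[
 \Omega\Bigl(\min\Bigl\{\frac nK,\;K+\frac{K^2\log\kappa}{B}\Bigr\}\Bigr)
\]
queries.
\end{corollary}

\begin{proof}
Since $K+K^2\log\kappa/B\le2K^3$, we may assume that $T\le c\min\{n/K,K^3\}$. In both models $M\le nBT$. So~\eqref{eq:main} gives $T\ge cK$ and $2BT\ge cK^2\log\kappa$.
\end{proof}

\subsection{The hard spectrum and a reduction to the Rayleigh quotient}

For the rest of this section, $K$ is a sufficiently large multiple of $4$, and $\kappa\ge K^{40}$. This suffices for Theorem~\ref{thm:main}, because decreasing $K$ by at most $3$ shrinks the class and affects only the constants. Let $k=K/2$. The \emph{low} eigenvalues are
\[
 \lambda_j=\Lambda\sin^2\frac{\theta_j}2\,,\qquad
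 \theta_j=\frac{(2j-1)\pi}{2k}\,,\qquad
 \Lambda=\frac1{\sin^2(\pi/(4k))}\,,\qquad j=1,\dots,k\,.
\]
The inequalities $2t/\pi\le\sin t\le t$ on $[0,\pi/2]$ give
\begin{equation}\label{eq:low}
 \lambda_1=1\,,\qquad \lambda_j\ge0.4\,(2j-1)^2\,,\qquad k^2\le\Lambda\le K^2\,.
\end{equation}
The \emph{high} eigenvalues are
\[
 \mu_i=\lambda_{k+1+i}=\rho\,e^{hi}\,,\qquad
 \rho=\frac{\kappa}{K^{24}}\,,\qquad
 h=\frac{48\log K}K\,,\qquad i=0,\dots,k-1\,.
\]
They lie in $[K^{16},\kappa]$, so the Haar ensemble with this spectrum is supported on $\cA(n,K,\kappa)$. We will show that short queries do not span any vector concentrated near the bottom of the spectrum.

\begin{proposition}[no small Rayleigh quotient]\label{prop:rayleigh}
Let $c_1=10^{-6}$, and let $A$ be drawn from the Haar ensemble with the spectrum above. Consider a deterministic algorithm with $1\le T\le\min\{n/(100K),K^3\}$ queries and query length at most $M$. Suppose that
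\[
 T\le c_1K\qquad\text{or}\qquad T+M/n\le c_1K^2\log\kappa\,.
\]
Then, with probability at least $1-4Ke^{-n/(200K)}$, every unit vector $x$ in the span of the queries has $x^\top Ax>256$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $b$ and the seed, and draw $A$ from the Haar ensemble. Choose a $1/(10\kappa)$-net of the ball of radius $2$ with at most $(1+40\kappa)^n\le2^{2n\log\kappa}$ points. Let the algorithm make one further query, at a point $x$ of the net closest to its output $\hat x$. The new algorithm has $T+1$ queries and query length at most $M+2n\log\kappa$. Suppose that~\eqref{eq:main} fails with $c=c_1/2$. Then Proposition~\ref{prop:rayleigh} applies to the new algorithm.

The vector $U^\top b$ is uniform on the sphere, and $n/K\ge K$. By chi-squared concentration, with probability $1-e^{-\Omega(K)}$ we have $0.9\le K\norm{P_ib}^2\le1.1$ for all $i$. By~\eqref{eq:low},
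\[
 \sum_{i=1}^K\frac1{\lambda_i}\le1+2.5\,\Bigl(\frac{\pi^2}8-1\Bigr)+\frac k\rho\le1.6\,.
\]
On this event, $\norm{x_\star}_A^2=\sum_i\norm{P_ib}^2/\lambda_i\le1.76/K$ and $\norm{P_1x_\star}^2=\norm{P_1b}^2\ge0.9/K$. Hence $\norm{P_1x_\star}\ge0.7\norm{x_\star}_A$.

Suppose in addition that $\hat x$ satisfies~\eqref{eq:goal}. Since $\kappa^{-1/2}\le\norm{x_\star}_A\le1$, we have $\norm{\hat x}\le\norm{\hat x}_A\le2$ and
\[
 \norm{x-\hat x}_A\le0.1\,\kappa^{-1/2}\le0.1\norm{x_\star}_A\,.
\]
Thus $\norm{x-x_\star}_A\le0.6\norm{x_\star}_A$. As $A\succeq I$, it follows that
\[
 \norm x\ge\norm{P_1x_\star}-\norm{x-x_\star}_A\ge0.1\norm{x_\star}_A\,,
 \qquad \norm x_A\le1.6\norm{x_\star}_A\,.
\]
So $x\ne0$ and $x^\top Ax\le256\norm x^2$. Success in the eigenvector task leads to the same conclusion, because then $\norm x\ge0.9$ and $\norm x_A\le\sqrt2+0.1$.

By Proposition~\ref{prop:rayleigh}, the algorithm therefore succeeds with probability $e^{-\Omega(K)}$ over the choice of $A$. This holds for every seed, which contradicts the assumed success probability.
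\end{proof}

\subsection{Lower bound for the Rayleigh quotient}

We need one polynomial inequality for each half of the spectrum. They are proved in Sections~\ref{sec:growth} and~\ref{sec:chebyshev}.

\begin{lemma}[growth of stable polynomials]\label{lem:growth}
Let $\eta=K^{-8}$ and $a_0,\dots,a_{k-1}\ge0$. Let $g$ be a complex polynomial of degree at most $K^3$ such that, for every $i$, $|g(z)|\le e^{a_i}$ on the disc $|z-\mu_i|\le\eta\mu_i$. Then
\[
 \log\max_{|z|\le\rho}|g(z)|\le\frac{20}K\sum_{i=0}^{k-1}a_i+75\,.
\]
\end{lemma}

\begin{lemma}[polynomials at Chebyshev nodes]\label{lem:chebyshev}
Let $p$ be a polynomial of degree less than $d\le k$, with coefficients in $\R^T$. Then
\[
 \max_{j\le k}\norm{p(\lambda_j)}^2\le3\,\Bigl(\frac dk\Bigr)^3\sum_{j=1}^k\lambda_j\norm{p(\lambda_j)}^2\,.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:rayleigh}]
We work on the event of Theorem~\ref{thm:stability}. Suppose that a unit vector $x$ in the span has $x^\top Ax\le256$, and let $f$ be its polynomial. Set $d=\lceil600c_1K\rceil+3$, so that $d/k\le0.002$ for large $K$. We first find a polynomial $p$ of degree less than $d$ with
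\begin{equation}\label{eq:truncate}
 \norm{f(z)-p(z)}\le2/\kappa\qquad\text{for all }z\in[0,K^2]\,.
\end{equation}

\textbf{Case 1: $T\le c_1K$.} Take $p=f$.

\textbf{Case 2: $T+M/n\le c_1K^2\log\kappa$.}
The gap at $\mu_i$ is at least $(1-e^{-h})\mu_i\ge\mu_i/K$. Since $T\le K^3$, the disc around $\mu_i$ in Theorem~\ref{thm:stability}(b) has radius at least $\mu_i/(20K^{7.5})\ge\eta\mu_i$. For each unit vector $e\in\CC^T$, apply Lemma~\ref{lem:growth} to $e^*f(z)$, with $a_i=H_{k+1+i}+\log(6\sqrt K)$. Together with~\eqref{eq:budget}, this yields
\[
 \log\max_{|z|\le\rho}\norm{f(z)}
 \le\frac{180}K\Bigl(T+\frac Mn\Bigr)+10\log(6\sqrt K)+75
 \le200c_1K\log\kappa\,.
\]
By Cauchy's estimate, the coefficient of $z^j$ in $f$ has norm at most $\kappa^{200c_1K}\rho^{-j}$. Also, $K^2/\rho=K^{26}/\kappa\le\kappa^{-1/3}$. Let $p$ consist of the terms of $f$ of degree less than $d$. On $[0,K^2]$, the error is at most
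\[
 \sum_{j\ge d}\kappa^{200c_1K-j/3}\le2\kappa^{200c_1K-d/3}\le2/\kappa\,,
\]
which is~\eqref{eq:truncate}.

\smallskip
We finish both cases together. By Theorem~\ref{thm:stability}(a),
\[
 \sum_{j\le k}\lambda_j\norm{f(\lambda_j)}^2\le4K\,x^\top Ax\le1024K\,.
\]
By~\eqref{eq:truncate}, the same sum with $p$ in place of $f$ is at most $2048K+8K^3/\kappa^2\le2100K$. Using (a) again, then~\eqref{eq:truncate} and Lemma~\ref{lem:chebyshev}, we obtain for every $j\le k$ that
\[
 \norm{P_jx}^2\le\frac8K\Bigl(\norm{p(\lambda_j)}^2+\frac4{\kappa^2}\Bigr)
 \le50400\,\Bigl(\frac dk\Bigr)^3+\frac{32}{K\kappa^2}<\frac1{100}\,.
\]
By~\eqref{eq:low}, at most $18$ of the distinct eigenvalues are at most $512$, and all of these are low. So more than half of the squared norm of $x$ lies on eigenvalues greater than $512$. This contradicts $x^\top Ax\le256$.
\end{proof}

\subsection{Growth of stable polynomials}\label{sec:growth}

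As in~\cite{MMS18}, we estimate the effect of a single root on a weighted average of $\log|g|$. Let $\ell=K/4$ and $w_j=he^{-hj/4}$ for $0\le j<\ell$. For large $K$, we have $h\le1$ and $h\ell=12\log K\ge10$, and therefore
\begin{equation}\label{eq:weights}
 1\le\sum_{j<\ell}w_j\le\frac h{1-e^{-h/4}}\le5\,.
\end{equation}
For $u\in\R$, define $\varphi(u)=\log\max\{|e^u-1|,\eta e^u\}$.

\begin{lemma}[contribution of one root]\label{lem:root}
For every $u\in\R$,
\[
 \sum_{j<\ell}w_j\,\varphi(u+hj)\ge\log(1+e^u)-61K^{-3}\,.
\]
\end{lemma}

\begin{proof}
Let $\psi(t)=\min\{-\log(1-e^{-|t|}),\log(2/\eta)\}$ and $t_+=\max\{t,0\}$. Then $\varphi(t)\ge t_+-\psi(t)$. For $t\ge0$, this follows by factoring out $e^t$. For $t<0$, it follows from $\max\{1-e^t,\eta e^t\}\ge\eta/2$. So it suffices to bound from below
\[
 \Psi(u)=\sum_{j<\ell}w_j\,\bigl((t_j)_+-\psi(t_j)\bigr)\,,\qquad t_j=u+hj\,.
\]
Note that $w_j=e^{u/4}\,he^{-t_j/4}$.

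We start with the negative terms. The function $-e^{-t/4}\log(1-e^{-|t|})=\sum_{m\ge1}e^{-m|t|-t/4}/m$ increases on $(-\infty,0)$ and decreases on $(0,\infty)$. Its integral over $\R$ is
\[
 \sum_{m\ge1}\frac2{m^2-1/16}\le\frac{16}{15}\cdot\frac{\pi^2}3<3.6\,.
\]
In the sum $\sum_jhe^{-t_j/4}\psi(t_j)$, compare each term with $|t_j|\ge h$ to the integral over the adjacent interval of length $h$ in the direction of the origin. These terms contribute at most $3.6$. At most two terms remain, and they contribute at most $2he^{h/4}\log(2K^8)\le0.4$ for large $K$. Hence
\begin{equation}\label{eq:negative}
 \sum_{j<\ell}w_j\,\psi(t_j)\le4e^{u/4}\,.
\end{equation}

\textbf{Case 1: $10-h\ell\le u\le0$.}
Here $t_0\le0$ and $t_{\ell-1}\ge9$, so at least $8/h-1$ of the points $t_j$ lie in $[1,9]$. On this interval $te^{-t/4}\ge3/4$. The positive terms thus sum to at least $\frac34(8-h)\,e^{u/4}\ge5e^{u/4}$. By~\eqref{eq:negative}, $\Psi(u)\ge e^{u/4}\ge\log(1+e^u)$.

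\textbf{Case 2: $u>0$.}
The function $\psi$ is nonincreasing on $[0,\infty)$. By~\eqref{eq:weights} and Case 1, $\Psi(u)\ge u+\Psi(0)\ge u+1\ge\log(1+e^u)$.

\textbf{Case 3: $u<10-h\ell$.}
By~\eqref{eq:negative}, $\Psi(u)-\log(1+e^u)\ge-5e^{u/4}\ge-5e^{5/2}K^{-3}\ge-61K^{-3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Suppose first that $|g(0)|\ge1$, and write $g(z)=g(0)\prod_\zeta(1-z/\zeta)$, where $\zeta$ runs over the roots with multiplicity. By Jensen's formula, the average of $\log|1-z/\zeta|$ over the circle $|z-\mu_i|=\eta\mu_i$ is
\[
 \log\frac{\max\{|\mu_i-\zeta|,\eta\mu_i\}}{|\zeta|}\ge\varphi\Bigl(\log\frac{\mu_i}{|\zeta|}\Bigr)\,.
\]
Consequently $\log|g(0)|+\sum_\zeta\varphi(\log(\mu_i/|\zeta|))\le a_i$ for every $i$. Fix $0\le r<\ell$, take $i=r+j<k$, and sum over $j<\ell$ with the weights $w_j$. There are at most $K^3$ roots and $\log|g(0)|\ge0$, so~\eqref{eq:weights} and Lemma~\ref{lem:root} give
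\[
 \log|g(0)|+\sum_\zeta\log\Bigl(1+\frac{\mu_r}{|\zeta|}\Bigr)\le\sum_{j<\ell}w_j\,a_{r+j}+61\,.
\]
Since $\mu_r\ge\rho$, the left-hand side is at least $\log\max_{|z|\le\rho}|g(z)|$. Now average over $r$. Each $a_i$ receives total weight at most $5/\ell=20/K$, which proves the lemma with $61$ in place of $75$.

If $|g(0)|<1$, apply this bound to $g+2$, with $a_i+\log3$ in place of $a_i$. On the disc $|z|\le\rho$, we have $\max|g|\le3\max|g+2|$. So the constant becomes $61+11\log3\le75$.
\end{proof}

\subsection{A useful fact about Chebyshev nodes}\label{sec:chebyshev}

The remaining lemma is a standard estimate for a Christoffel function.

\begin{proof}[Proof of Lemma~\ref{lem:chebyshev}]
The function $p(\Lambda\sin^2(\theta/2))$ is a cosine polynomial of degree less than $d$. Hence there are vectors $y_0,\dots,y_{d-1}$ with
\[
 \sin\frac\theta2\;p\Bigl(\Lambda\sin^2\frac\theta2\Bigr)=\sum_{m<d}y_m\sin\frac{(2m+1)\theta}2\,.
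\]
We have $\sum_{j\le k}\cos(l\theta_j)=0$ for $0<l<2k$. So the sines on the right are orthogonal on the nodes $\theta_j$, each with squared norm $k/2$. By~\eqref{eq:low},
\[
 \sum_{j\le k}\lambda_j\norm{p(\lambda_j)}^2=\frac{\Lambda k}2\sum_{m<d}\norm{y_m}^2\ge\frac{k^3}2\sum_{m<d}\norm{y_m}^2\,.
\]
On the other hand, $|\sin((2m+1)t)|\le(2m+1)|\sin t|$. By the Cauchy--Schwarz inequality,
\[
 \norm{p(\lambda_j)}^2\le\Bigl(\sum_{m<d}(2m+1)\norm{y_m}\Bigr)^2\le\frac{4d^3}3\sum_{m<d}\norm{y_m}^2\,.
\]
The two displays together prove the lemma.
\end{proof}

\appendix

\section{Upper bounds for quadratics with few distinct eigenvalues}

This appendix gives the matching algorithms. They use only the standard idea of computing a Krylov sequence to high precision, and they do not need to know the eigenvalues.

\begin{theorem}[upper bounds for memory and precision]\label{thm:upper}
Let $\kappa\ge2$, $K\le n$, $0<\varepsilon\le1/2$, and $B_\star=K\log\kappa+\log(n/\varepsilon)$. For every $A\in\cA(n,K,\kappa)$, a deterministic algorithm can find $\hat x$ with $\norm{\hat x-x_\star}_A\le\varepsilon\norm{x_\star}_A$ in either of the following ways:
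\begin{enumerate}
 \item with at most $3K$ queries and $O(nB_\star)$ bits of memory;
 \item for any integer $B\ge1$, with $O(K+KB_\star/B)$ queries in $\{0,\dots,2^B-1\}^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\tau=2^{-\lceil CB_\star\rceil}$ for a large universal constant $C$, and let $[\,\cdot\,]$ round each coordinate to the nearest multiple of $\tau$. Call a quantity \emph{negligible} if its absolute value is at most $\tau\sqrt n\,\kappa^{O(K)}$, with an implied constant independent of $C$. Define $v_0=[b]$ and $v_{j+1}=[Av_j]$. By induction,
\[
 \norm{v_j-A^jb}\le\tau\sqrt n\,(1+\kappa+\dots+\kappa^j)\,,
\]
which is negligible for $j<2K$.

For $y\in\R^K$, indexed from $0$, let $x(y)=\sum_{j<K}y_jA^jb$. With $m_j=b^\top A^jb$, we have
\[
 E(y):=\sum_{i,j<K}y_iy_j\,m_{i+j+1}-2\sum_{j<K}y_jm_j=\norm{x(y)-x_\star}_A^2-\norm{x_\star}_A^2\,.
\]
The product $\prod_i(1-z/\lambda_i)$ over the distinct eigenvalues annihilates $A$, and the absolute values of its coefficients sum to at most $2^K$. So $x_\star=x(y_\star)$ for some $y_\star$ with $\norm{y_\star}_1\le2^K$. Let $\mathcal Y=\{y\in(\tau\mathbb Z)^K:\norm y_1\le2^K\}$. Rounding $y_\star$ toward zero gives $y'\in\mathcal Y$ for which $\norm{x(y')-x_\star}_A^2$ is negligible.

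In a first pass, the algorithm generates $v_0,\dots,v_{2K-1}$, keeping only the current vector and the scalars $[b^\top v_j]$. Substituting these scalars for the $m_j$ gives a function $\widetilde E$ whose difference from $E$ is negligible on $\mathcal Y$. Let $\hat y$ minimize $\widetilde E$ on $\mathcal Y$. Comparison with $y'$ shows that $\norm{x(\hat y)-x_\star}_A^2$ is negligible. In a second pass, the algorithm regenerates $v_0,\dots,v_{K-1}$ and accumulates $\hat x=\sum_j\hat y_jv_j$ exactly. Then $\norm{\hat x-x_\star}_A^2$ is negligible as well. For large $C$, it is at most $\varepsilon^2/\kappa\le\varepsilon^2\norm{x_\star}_A^2$.

The two passes use at most $3K$ queries. They store $O(n+K)$ multiples of $\tau^2$, each of size $\kappa^{O(K)}$, and hence $O(nB_\star)$ bits. This proves the first claim.

For the second claim, note that each $v_j/\tau$ is an integer vector with $O(B_\star)$ bits per coordinate. Expand its positive and negative parts in base $2^B$, and query the $O(1+B_\star/B)$ digit vectors. The responses determine $Av_j$ by linearity.
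\end{proof}

\begin{remark}
CG itself attains the bounds in the first claim. In the form given in~\cite[Theorem 2]{MMS18}, Greenbaum's theorem states that, for $\sigma\le1$, $K$ steps of CG with $O(\log(nK\kappa/\sigma))$ bits of precision give $\norm{\hat x-x_\star}\le2\kappa\bar\delta$. Here $\bar\delta$ is the least uniform error with which a polynomial of degree less than $K$ approximates $1/z$ on the real $\sigma$-neighborhood of the spectrum. For $\sigma\le1/2$, interpolation at the eigenvalues gives $\bar\delta\le2\sigma(\kappa+1)^K$. So $\sigma=\varepsilon\kappa^{-O(K)}$ suffices, which corresponds to $O(B_\star)$ bits of precision.
\end{remark}

\end{document}
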